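\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention*}{Convention}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\normalfont(\roman*)}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\oo}{\mathfrak o}
\newcommand{\dO}{\dot{\mathcal O}}
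\newcommand{\doo}{\dot{\mathfrak o}}
\newcommand{\dv}{\dot v}
\newcommand{\dG}{\dot\Gamma}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Tsh}{T^{\mathrm{sh}}}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Model completeness for the exponential field of transseries with the shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ordered valued exponential field of logarithmic-exponential transseries, expanded by the shift $f(x)\mapsto f(x+1)$, is model complete.
We axiomatize its theory and deduce that it is decidable relative to the real exponential field, that it is o-minimal at infinity, and that it induces no new structure on the real exponential field.
The proof rests on an Ax--Kochen--Ershov principle that reduces exponential difference equations to differential equations over a residue field.
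\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Transseries are formal series in an infinite variable $x$ whose monomials are built from $x$ using $\exp$ and $\log$.
They go back to Dahn and G\"oring~\cite{DG87} and to \'Ecalle~\cite{Eca92}, and they form an elementary extension $\T$ of the real exponential field $\R_{\exp}$~\cite{DMM97}.
Two operators on $\T$ are basic in asymptotics:\ the derivation and the \emph{shift}
\[
\sigma\colon\T\to\T,\qquad f(x)\mapsto f(x+1).
\]
The derivation is known to be tame.
Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH17} proved model completeness for the valued differential field $\T$, and Kaplan~\cite{Kap} extended this to its expansion by $\exp$.

The shift governs the asymptotics of recurrences, such as
\[
y(x+1)=xy(x),\qquad y(x+1)=\log(1+y(x)),\qquad y(x+1)=y(x)+\exp(-y(x)).
\]
Ordered fields of germs closed under the shift were studied by Boshernitzan~\cite{Bos84}.
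On the model-theoretic side, Durhan and Onay~\cite[Section~8]{DO15} found a coarsening of the valuation on $\T$ to which their relative quantifier elimination for valued difference fields applies.
Their result does not determine the theory of the residue difference field, and it does not cover the exponential.
No general theory of generic automorphisms can fill this gap:\ by Kikyo and Shelah~\cite{KS02}, the theory of $\R_{\exp}$ with an arbitrary automorphism has no model companion.

In this paper we determine the theory of $\T_\sigma$, the ordered valued exponential field $\T$ expanded by $\sigma$.

\begin{theoremA}[Corollary~\ref{cor:main}]\label{thm:A}
The theory of $\T_\sigma$ is model complete in the language of ordered valued exponential fields with an automorphism.
\end{theoremA}

The axioms for $\T_\sigma$ refer to a differential field.
The operator $x(\sigma-1)$ is not a derivation, but it induces one on the residue field of the ring of elements that are smaller than all positive powers of $x$.

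\begin{theoremA}[Corollary~\ref{cor:main}]\label{thm:B}
An ordered valued exponential field $K$ with an automorphism $\sigma$ and fixed field $C$ is elementarily equivalent to $\T_\sigma$ if and only if the following hold:
\begin{enumerate}[label=\normalfont(\arabic*)]
\item\label{ax1} As an ordered exponential field, $K\equiv\R_{\exp}$. The valuation ring is the convex hull of $C$, and $C$ maps onto the residue field. We have $f<\sigma^nf<\exp f$ for all $f>C$ and $n\geq1$, and $\sigma x=x+1$ for some $x\in K$.
\item\label{ax2} The residue field $\dot K$ of the ring $\{f:|f|\leq x^c\text{ for all positive }c\in C\}$, with the derivation induced by $x(\sigma-1)$, is $\omega$-free and newtonian.
\item\label{ax3} $K$ is $\sigma$-henselian in the sense of Definition~\ref{def:hensel}.
\end{enumerate}
In particular, the theory of $\T_\sigma$ is decidable relative to the theory of $\R_{\exp}$.
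\end{theoremA}

By Macintyre and Wilkie~\cite{MW96}, Schanuel's conjecture therefore yields an algorithm that decides whether a system of exponential-algebraic difference equations and inequalities over $\Q(x)$ has a solution in $\T$.
Our main tool is an Ax--Kochen--Ershov principle that does not need axiom~\ref{ax2}.

\begin{theoremA}[Theorem~\ref{thm:AKE}]\label{thm:C}
Let $K$ and $L$ satisfy~\ref{ax1} and~\ref{ax3}, let $E$ be a common substructure satisfying~\ref{ax1}, and let $L$ be $|K|^+$-saturated.
Then every embedding $\dot K\to\dot L$ over $\dot E$ of ordered valued differential fields that preserves logarithms is induced by an embedding $K\to L$ over $E$.
\end{theoremA}

This principle also restricts the definable sets.

\begin{theoremA}[Corollaries~\ref{cor:infty} and~\ref{cor:constants}]\label{thm:D}
Let $X\subseteq\T^n$ be definable in $\T_\sigma$ with parameters.
Then $X\cap\R^n$ is definable in $\R_{\exp}$.
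If $n=1$, then $X$ or its complement contains an interval $(a,+\infty)$.
\end{theoremA}

Thus, in a family of exponential-algebraic difference systems with real parameters, the parameters for which a transseries solution exists form a set with finitely many connected components.
Our results apply equally to the automorphisms $f(x)\mapsto f(qx)$ and $f(x)\mapsto f(x^q)$ for real $q>1$.
Some restriction on the automorphism is needed, since $f(x)\mapsto f(\exp x)$ lets one define $\Z$; see Subsection~\ref{subsec:other}.

\subsection*{Strategy and outline}
We extend embeddings in three steps, according to whether a new element enlarges the residue field $\dot K$, is immediate, or enlarges the value group.
The coarsening is chosen so that each step is manageable.
The delicate asymptotic phenomena behind $\omega$-freeness all take place in $\dot K$, where we can use the differential theory of~\cite{ADH17,Kap}.
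Outside $\dot K$, the jets $(y,\sigma y,\ldots,\sigma^my)$ of the points of a ball span a lattice that is diagonal up to a factor $x^m$, and this makes minimal equations quasilinear.
Once $\dot K$ has been embedded and no immediate elements are left, the remaining elements come from transexponential ones, on which $\sigma$ acts freely.

Several ingredients have predecessors.
As in~\cite[Section~4]{DMM94} and~\cite{Kap}, we work with fields closed under $\log$ and add exponentials afterwards.
Our Hensel axiom is modeled on those for valued differential and difference fields~\cite{Sca00,BMS07,AD11,DO15} and their analytic and o-minimal versions~\cite{Rid17,KP23}.
Coarsenings with an $H$-field as residue field are used in the differential setting by Pynn-Coates~\cite{PC24}.

Section~\ref{sec:prelim} collects background.
Section~\ref{sec:shift} introduces shift fields and their residue fields, and Section~\ref{sec:ql} introduces $\sigma$-henselianity.
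Theorem~\ref{thm:C} is proved in Section~\ref{sec:emb} and applied in Section~\ref{sec:mc}.
In Section~\ref{sec:T} we verify the axioms in $\T_\sigma$.
Section~\ref{sec:open} lists some questions.

\section{Preliminaries}\label{sec:prelim}
We follow the notation of~\cite{ADH17}.
In particular, $m,n$ range over $\N$, and in a field with valuation $v$ we write $f\preceq g$, $f\prec g$, $f\asymp g$, and $f\sim g$ for $vf\geq vg$, $vf>vg$, $vf=vg$, and $f-g\prec f$.

\subsection{O-minimal fields}
Let $T$ be the theory of $\R_{\exp}$ and let $T_0$ be the theory of the real field with $\exp|_{[0,1]}$.
Both are model complete and o-minimal~\cite{Wil96}, and $T_0$ is polynomially bounded with field of exponents $\Q$.
A \textbf{$T_0$-subfield} of $M\models T_0$ is an elementary substructure $E$ of $M$, and $E\langle A\rangle$ denotes the $T_0$-definable closure of $E\cup A$.
A \textbf{$T_0$-embedding} is an elementary embedding of models of $T_0$.
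Recall that the $T_0$-type of $a\notin E$ over $E$ is determined by its cut.
We use the mean value theorem and $C^2$ cell decomposition freely.

Every convex subring of a model of $T_0$ is $T_0$-convex, so the following is available.

\begin{fact}[{\cite{DL95}, \cite[Section~5]{vdD97}, \cite[Section~9]{DS00}}]\label{fact:convex}
Let $M\models T_0$ and let $V$ be a convex subring of $M$, with valuation $w$ and residue map $f\mapsto\bar f$.
Let $E$ be a $T_0$-subfield of $M$ with residue field $\bar E$, and let $a\in M\setminus E$.
\begin{enumerate}
\item\label{cv1} $\bar M$ is a model of $T_0$ and $\bar E$ is a $T_0$-subfield of it. The residue map is a $T_0$-embedding on every $T_0$-subfield contained in $V$, and some such subfield of $E$ maps onto $\bar E$.
\item\label{cv2} If $w(a-b)\in w(E^\times)$ for all $b\in E$, then $E\langle a\rangle$ has value group $w(E^\times)$.
\item\label{cv3} If $wa\notin w(E^\times)$, then $E\langle a\rangle$ has value group $w(E^\times)\oplus\Q wa$ and residue field $\bar E$.
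\item\label{cv4} If $a\in V$ and $\bar a\notin\bar E$, then $E\langle a\rangle$ has value group $w(E^\times)$ and residue field $\bar E\langle\bar a\rangle$.
\item\label{cv5} Suppose $V\neq M$, and let $V'$ be a proper convex subring of $M'\models T_0$. Every $T_0$-embedding $\iota\colon E\to M'$ with $\iota^{-1}(V')=V\cap E$ is a partial elementary map $(M,V)\to(M',V')$.
\end{enumerate}
\end{fact}

Now let $K,L\models T$.
A \textbf{log-subfield} of $K$ is a $T_0$-subfield closed under $\log$, and a \textbf{log-embedding} is a $T_0$-embedding of a log-subfield that commutes with $\log$.
A log-subfield that is closed under $\exp$ is an elementary substructure of $K$; see~\cite{Res93} or~\cite[Theorem~B]{DS00}.
An element is \textbf{finite} if it lies in the convex hull of $\Z$, and $w_0$ is the valuation given by the ring of finite elements.
Note that $\exp|_{[-n,n]}$ and $\log|_{[1/n,n]}$ are $T_0$-definable without parameters.

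\begin{remark}\label{rem:logtest}
Let $E$ be a $T_0$-subfield of $K$ and $\iota\colon E\to L$ a $T_0$-embedding.
Suppose that $w_0(E^\times)$ is spanned over $\Q$ by the values of elements $f\in E^>$ with $\log f\in E$ and $\iota\log f=\log\iota f$.
Then $E$ is a log-subfield and $\iota$ is a log-embedding.
Indeed, every element of $E^>$ is a product of rational powers of such $f$ and an element of some interval $[1/n,n]$.
\end{remark}

The next lemma is from~\cite[Section~4]{DMM94}; we recall the short proof.

\begin{lemma}\label{lem:exp}
Let $\iota\colon E\to L$ be a log-embedding, let $g\in E$, and suppose $u:=\exp g\notin E$.
Then $w_0u\notin w_0(E^\times)$, and $\iota$ extends uniquely to a log-embedding of $E\langle u\rangle$.
Consequently, every log-embedding is a partial elementary map of models of $T$.
\end{lemma}
\begin{proof}
If $w_0u=w_0e$ with $e\in E^>$, then $g-\log e$ is finite, so $u\in E$.
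This gives the first claim.
For $e\in E^>$ we have $e<u$ if and only if $\log e<g$, so $\exp\iota g$ realizes the image of the cut of $u$.
The resulting $T_0$-embedding of $E\langle u\rangle$ is a log-embedding by Fact~\ref{fact:convex}\ref{cv3} and Remark~\ref{rem:logtest}.
Iterating, we extend $\iota$ to an elementary substructure of $K$, and we conclude by model completeness of $T$.
\end{proof}

\subsection{Logarithmic \texorpdfstring{$H$}{H}-fields}
An \textbf{$H$-field} is an ordered differential field $k$ with constant field $C$ such that $f'>0$ for all $f>C$ and $C$ maps onto the residue field of its convex hull.
This convex hull is taken as the valuation ring, with value group $\Gamma$.
Put $f^\dagger:=f'/f$ and $\psi(vf):=v(f^\dagger)$ for $vf\neq0,\infty$.
The value $\psi(\gamma)$ depends only on the archimedean class $[\gamma]$.
We use the first-order conditions of \emph{$\omega$-freeness} and \emph{newtonianity}~\cite[Section~11.7 and Chapter~14]{ADH17} almost only through the following.

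\begin{fact}[{\cite[6.5.4, 11.4.7, 11.4.8, 14.0.2, 14.2.2, and Sections~11.7, 13.6]{ADH17}}]\label{fact:ADH}
Let $k$ be an $H$-field.
\begin{enumerate}
\item\label{adh1} $[\psi(\alpha)-\psi(\beta)]<[\alpha-\beta]$ for distinct nonzero $\alpha,\beta\in\Gamma$.
\item\label{adh2} If $k$ is $\omega$-free, then so is every $H$-subfield $k_0$ with $\Gamma_{k_0}^<$ cofinal in $\Gamma^<$.
\item\label{adh3} If $k$ is newtonian, then every nonzero linear differential operator over $k$ is surjective on $k$.
\item\label{adh4} Let $k$ be real closed, $\omega$-free, and newtonian, and let $k'$ be a differentially algebraic $H$-field extension with constant field $C$. Then $\Gamma^<$ is cofinal in $\Gamma_{k'}^<$, and for each $f\in k'\setminus k$ there is $b\in k$ with $v(f-b)\notin\Gamma$.
\end{enumerate}
\end{fact}

By a \textbf{logarithmic $H$-field} we mean a real closed $H$-field $k$ with an ordered group embedding $\log\colon k^>\to k$ such that $(\log f)'=f^\dagger$ for all $f>0$, and such that $\log(C^>)=C$ and the resulting exponential makes $C$ a model of $T$.
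These are the real closed models of the theory $T_{\log}$ of~\cite{Kap}.
Call $k$ \textbf{closed} if it is $\omega$-free and newtonian and $\log$ is surjective.

\begin{fact}[{\cite[Proposition~4.6, Theorem~6.3, Corollary~6.9]{Kap}}]\label{fact:Kap}\
\begin{enumerate}
\item\label{kap1} Every $\omega$-free logarithmic $H$-field $k$ has a closed extension $k^\#$ that is differentially algebraic over $k$ and has the same constant field.
\item\label{kap2} Two closed logarithmic $H$-fields are elementarily equivalent over any common $\omega$-free logarithmic $H$-subfield.
\item\label{kap3} Every subset of $C^n$ definable with parameters in a closed logarithmic $H$-field is definable in the exponential field $C$.
\end{enumerate}
\end{fact}

\section{Shift fields}\label{sec:shift}

\begin{definition}
Let $K\models T$ have an automorphism $\sigma$ with fixed field $C$.
Let $\cO$ be the convex hull of $C$, with maximal ideal $\oo$.
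We call $K$ a \textbf{shift field} if
\begin{enumerate}[label=\normalfont(S\arabic*)]
\item\label{S1} $\sigma f>f$ for all $f>C$;
\item\label{S2} $\cO=C+\oo$;
\item\label{S3} $\sigma^nf<\exp f$ for all $f>C$ and all $n$;
\item\label{S4} $\sigma x=x+1$ for some $x\in K$.
\end{enumerate}
\end{definition}

\begin{convention*}
From now on $K$ is a shift field and $x$ is as in~\ref{S4}.
The relations $\preceq,\prec,\asymp,\sim$ refer to $\cO$.
We put $\xi:=\log x$, $\Delta:=\sigma-1$, and $\delta:=x\Delta$.
\end{convention*}

The field $C$ is definably closed, hence an elementary substructure of the exponential field $K$.
Since $\Delta\cO\subseteq\oo$, we have $x\notin\cO$, and so $x>C$ by~\ref{S1}.
Here is the analog of l'H\^opital's rule.

\begin{lemma}\label{lem:stolz}
Let $g\neq0$ and $g\not\asymp1$.
Then $\Delta g\neq0$, and for all $f\in K$,
\[
f\prec g\ \Rightarrow\ \Delta f\prec\Delta g,\qquad f\preceq g\ \Rightarrow\ \Delta f\preceq\Delta g.
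\]
\end{lemma}
\begin{proof}
Assume $g>0$ and $f\prec g$.
If $g\succ1$, then $\Delta g+c\Delta f>0$ for all $c\in C$ by~\ref{S1}.
If $g\prec1$, then~\ref{S1} applied to $1/(g+cf)$ gives $\Delta g+c\Delta f<0$ for all $c\in C$.
Either way $\Delta g\neq0$ and $\Delta f\prec\Delta g$.
For the second implication, subtract a constant multiple of $g$ from $f$.
\end{proof}

\subsection{The residue \texorpdfstring{$H$}{H}-field}
Put $x^c:=\exp(c\xi)$ and consider the convex ring and its maximal ideal
\[
\dO:=\{f:|f|\leq x^c\text{ for all }c\in C^>\},\qquad\doo=\{f:|f|\leq x^{-c}\text{ for some }c\in C^>\}.
\]
Let $\dv\colon K^\times\to\dG$ be the corresponding valuation and $f\mapsto\dot f\colon\dO\to\dot K$ the residue map.
By a \textbf{unit} we mean a unit of $\dO$.
Thus $f\neq0$ is a unit if and only if $\log|f|\prec\xi$.
The ring $\dO$ is definable and does not depend on the choice of $x$.
Since $\sigma x\sim x$, we have $\sigma\dO=\dO$, so $\sigma$ acts on $\dG$.
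For a subfield $E$ we write $\dot E$ and $\dG_E$ for its residue field and value group with respect to $\dv$.

Call a logarithmic $H$-field $k$ \textbf{flat} if it has an element $\xi\succ1$ with $\xi'=1$ and $\log(k^>)=\{f:f\prec\xi\}$.

\begin{lemma}\label{lem:residue}\
\begin{enumerate}
\item\label{res1} If $f$ is a unit, then $\delta(f)\prec f$. If $f\neq0$ is not a unit, then $\delta(f)\succeq\sigma(f)$.
\item\label{res2} $\delta$ maps each of $\cO$, $\dO$, and $\doo$ into itself. In particular, $\sigma$ induces the identity on $\dot K$.
\item\label{res3} $\delta$ and $\log$ make $\dot K$ a flat logarithmic $H$-field with constant field $C$, and $\dot\xi'=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\delta(\xi)\sim1$ and $\delta(x^c)\sim cx^c$ for $c\in C^\times$.
Let $f>0$ and $h:=\Delta\log f$, so $\sigma f/f=\exp h$.
By Lemma~\ref{lem:stolz}, $h\prec1/x$ if $f$ is a unit, and $h\succeq1/x$ otherwise.
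As $\Delta f/f=\exp(h)-1$ and $\Delta f/\sigma f=1-\exp(-h)$, we get~\ref{res1}.
For~\ref{res2}, compare $f$ with $\xi$ or with $x^{\pm c}$ and use Lemma~\ref{lem:stolz}.

The identity $\delta(fg)=f\delta(g)+g\delta(f)+x^{-1}\delta(f)\delta(g)$ shows that $\delta$ induces a derivation on $\dot K$.
Let $u\not\asymp1$ be a unit.
Then $u\succ x^{-c}$, hence $\delta(u)\succ x^{-c}$, for all $c\in C^>$.
So $\dot u'\neq0$, and $\dot u'>0$ if $u>C$.
With~\ref{S2} this shows that $\dot K$ is an $H$-field with constant field $C$.
Finally, $\log$ maps the positive units onto $\{f:f\prec\xi\}$ and $1+\doo$ onto $\doo$, and for a positive unit $u$,
\[
\delta(\log u)=x\log\big(1+x^{-1}\delta(u)/u\big)\in\delta(u)/u+\doo.\qedhere
\]
\end{proof}

\subsection{Flat logarithmic \texorpdfstring{$H$}{H}-fields}
The logarithm on $\dot K$ is not surjective, so Fact~\ref{fact:Kap} does not apply to $\dot K$ directly.
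We recover a flat field from its closure, using the iteration of logarithmic derivatives from~\cite[Section~16.1]{ADH17}.

\begin{proposition}\label{prop:flat}
Let $k$ and $l$ be flat, $\omega$-free, newtonian logarithmic $H$-fields.
\begin{enumerate}
\item\label{flat1} $k$ and $l$ are elementarily equivalent over any common $\omega$-free logarithmic $H$-subfield.
\item\label{flat2} Every subset of $C_k^n$ definable with parameters in $k$ is definable in the exponential field $C_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $C=C_k$, and let $\xi\in k$ witness flatness.
The convex ring
\[
W:=\{f\in k^\#:|f|\leq\exp(c\xi)\text{ for all }c\in C^>\}=\{f\in k^\#:f\preceq1\text{ or }f^\dagger\prec1\}
\]
is definable without parameters and contains $k$.
Let $k'$ be its residue field.
The argument for Lemma~\ref{lem:residue}, with l'H\^opital's rule and $\exp(c\xi)$ in place of Lemma~\ref{lem:stolz} and $x^c$, shows that $k'$ is a logarithmic $H$-field extension of $k$ with constant field $C$, in which $f^\dagger\prec1$ for all $f\neq0$.
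It is differentially algebraic over $k$.
We show that $k'=k$.
Then $k$ is interpreted in $k^\#$ by formulas that do not depend on $k$, and both claims follow from Fact~\ref{fact:Kap}.

Every $g\prec1$ in $k$ is a logarithmic derivative in $k$, since $g$ has an integral $h\in k$ and $h\prec\xi$.
Suppose $f_0\in k'\setminus k$.
Given $f_n\in k'\setminus k$, choose $b_n\in k$ with $v(f_n-b_n)\notin\Gamma$ by Fact~\ref{fact:ADH}\ref{adh4}, and put $f_{n+1}:=(f_n-b_n)^\dagger\prec1$.
Then $f_{n+1}\notin k$, for otherwise $f_n-b_n$ would be a constant multiple of an element of $k$.
As $b_{n+1}\preceq f_{n+1}\prec1$, we have $b_{n+1}=e_n^\dagger$ with $e_n\in k^\times$.
Put $\beta_n:=v((f_n-b_n)/e_n)\notin\Gamma$.
Then
\[
\psi(\beta_n)=v(f_{n+1}-b_{n+1})\in\beta_{n+1}+\Gamma,
\]
so $\psi(\beta_n)\notin\Gamma$ and $[\beta_n]\notin[\Gamma]$ for all $n$.
By cofinality there is a nonzero $\gamma\in\Gamma$ with $[\gamma]<[\beta_n]$, and Fact~\ref{fact:ADH}\ref{adh1} gives
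\[
[\beta_{n+1}]\leq[\psi(\beta_n)-\psi(\gamma)]<[\beta_n-\gamma]=[\beta_n].
\]
Hence the $\beta_n$ are $\Q$-linearly independent over $\Gamma$.
This is impossible, because $f_0$ generates a differential field of finite transcendence degree over $k$.
\end{proof}

\section{Quasilinear difference equations}\label{sec:ql}
Fix $m$ and put $Jy:=(y,\sigma y,\ldots,\sigma^my)$.
We write $J_m$ when $m$ varies.
An operator $A=\sum_{i\leq m}a_i\sigma^i$ in the skew polynomial ring $K[\sigma]$ is identified with the linear form $p\mapsto\sum_ia_ip_i$ on $K^{m+1}$, so that $A(y)=A(Jy)$.
For $z\in K$, we distinguish the value $A(z)$ from the product $Az\in K[\sigma]$; for example, $\delta z=\delta(z)+\sigma(z)\delta$.

For $j\leq i$, the coefficient of $\sigma^j$ in $\delta^i$ is a polynomial in $\Z[x]$ with leading term $(-1)^{i-j}\binom ijx^i$.
So $1,\delta,\ldots,\delta^m$ is a basis for the operators of order at most $m$.

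\subsection{Lattices of jets}
For $\gamma\in\dG$, let $\Lambda_\gamma\subseteq K^{m+1}$ be the $\dO$-module generated by the $Jy$ with $\dv y\geq\gamma$.
Put
\[
v_A(\gamma):=\min\{\dv(A(p)):p\in\Lambda_\gamma\}\in\dG\cup\{\infty\}.
\]
The minimum exists by the next lemma.

\begin{lemma}\label{lem:lattice}
Let $\gamma=\dv z$ and $D:=\prod_{i\leq m}\sigma^i(z)\dO$.
\begin{enumerate}
\item\label{lat1} $\Lambda_\gamma=\{p:(\delta^iz^{-1})(p)\in\dO\text{ for all }i\leq m\}$, and $\Lambda_\gamma$ has basis $J(z),J(z\xi),\ldots,J(z\xi^m)$. If $Az=\sum_ib_i\delta^i$, then $v_A(\gamma)=\min_i\dv b_i$.
\item\label{lat2} $\Lambda_{\gamma'}\subseteq\doo\Lambda_\gamma$ for $\gamma'>\gamma$, and $\Lambda_{\gamma+\dv x^c}=x^c\Lambda_\gamma$ for $c\in C$.
\item\label{lat3} $x^{-m}D\subseteq\Lambda_\gamma\subseteq D$.
\item\label{lat4} If $A\neq0$, then $v_A$ is a strictly increasing bijection $\dG\to\dG$.
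\end{enumerate}
\end{lemma}
\begin{proof}
The inclusion $\subseteq$ in~\ref{lat1} holds since $\delta$ preserves $\dO$.
The matrix $(\delta^i(\xi^j))_{i,j\leq m}$ reduces to the Wronskian matrix of $1,\dot\xi,\ldots,\dot\xi^m$, so it is invertible over $\dO$.
This gives the rest of~\ref{lat1}.
The first part of~\ref{lat2} holds since $\delta$ preserves $\doo$.
Since $\delta$ preserves $x^c\dO$, we have $\Lambda_{\gamma+\dv x^c}\subseteq x^c\Lambda_\gamma$, and the reverse inclusion follows by using $-c$.
Part~\ref{lat3} follows from $\sigma\dO=\dO$ and the description of the coefficients of $\delta^i$.

By~\ref{lat2}, $v_A$ is strictly increasing.
Given $\beta\in\dG$, let $\gamma$ be the largest of the values $\sigma^{-i}(\beta-\dv a_i)$ with $a_i\neq0$.
Then $\min_i(\dv a_i+\sigma^i\gamma)=\beta$, so $\beta\leq v_A(\gamma)\leq\beta+\dv x^{-m}$ by~\ref{lat3}.
Now note that
\begin{equation}\label{eq:powers}
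0\leq\alpha\leq\dv x^{-n}\quad\Longrightarrow\quad\alpha=\dv x^{-c}\text{ for some }c\in C,
\end{equation}
by~\ref{S2} applied to $\xi^{-1}\log|f|$, where $\dv f=\alpha$.
So $v_A(\gamma)=\beta+\dv x^{-c}$ for some $c\in C$, and then $v_A(\gamma+\dv x^c)=\beta$ by~\ref{lat2}.
\end{proof}

\subsection{\texorpdfstring{$\sigma$}{sigma}-henselianity}
A \textbf{ball} is a set $B=B(b,\gamma):=\{y:\dv(y-b)\geq\gamma\}$, and $\gamma\in\dG$ is its \textbf{radius}.
Its \textbf{box} is $B^{(m)}:=Jb+\Lambda_\gamma$.
This is a convex open set that contains $Jy$ for all $y\in B$ and does not depend on the center $b$.

Let $G$ be a function of $m+1$ variables that is $T_0$-definable with parameters.
Put $G[y]:=G(Jy)$, and view the differential $dG(p)=\sum_i\partial_iG(p)\sigma^i$ as an operator.
We say that $G$ is \textbf{quasilinear on $B$} if $G$ is $C^1$ on $B^{(m)}$ and there is an operator $A\neq0$ with
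\[
v_{dG(p)-A}(\gamma)>v_A(\gamma)\quad\text{for all }p\in B^{(m)}.
\]
In that case $A$ may be replaced by any $dG(p)$ with $p\in B^{(m)}$ without changing $v_A(\gamma)$, and the mean value theorem gives
\begin{equation}\label{eq:mvt}
\dv\big(G(q)-G(p)-A(q-p)\big)>v_A(\gamma)\quad\text{for all }p,q\in B^{(m)}.
\end{equation}
We say that $G$ is \textbf{regular on $B$} if it is quasilinear on every ball contained in $B$.

\begin{definition}\label{def:hensel}
$K$ is \textbf{$\sigma$-henselian} if the following holds for all $m$ and $G$:\ whenever $G$ is regular on $B=B(b,\gamma)$ and $\dv G[b]\geq v_{dG(Jb)}(\gamma)$, there is $y\in B$ with $G[y]=0$.
\end{definition}

This is a recursive scheme of first-order axioms.
Regularity quantifies over jets of elements of $K$, so we need a criterion for it that involves only the valued field structure.
Say that $G$ satisfies condition (R) on $B=B(b,\dv z)$ if $G$ is $C^2$ on $B^{(m)}$, $\partial_mG$ has no zero there, and
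\[
\dv\big(\sigma^i(z)\,\partial_i\partial_jG(p)\big)\geq\dv\big(x^m\,\partial_jG(q)\big)\quad\text{for all }i,j\leq m\text{ and }p,q\in B^{(m)}.
\]
This condition passes to smaller balls.

\begin{lemma}\label{lem:regular}
Suppose $G$ satisfies \textup{(R)} on a ball $B$ of radius $\gamma$.
\begin{enumerate}
\item\label{reg1} $G$ is regular on every ball $B'\subseteq B$ of radius $\gamma'>\gamma+\dv x^{-2m}$.
\item\label{reg2} If $G$ is quasilinear on $B$, then $G$ is regular on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
For~\ref{reg1} it suffices to show that $G$ is quasilinear on $B'$.
Let $p,q$ lie in the box of $B'$, and put $A:=dG(q)$.
By Lemma~\ref{lem:lattice}\ref{lat3}, $p_i-q_i\in x^{-2m}\sigma^i(z)\doo$.
So (R) and the mean value theorem give $\partial_jG(p)-\partial_jG(q)\in x^{-m}\partial_jG(q)\doo$ for all $j$.
Using Lemma~\ref{lem:lattice}\ref{lat3} twice more,
\[
v_{dG(p)-A}(\gamma')>\min_j\big(\dv(x^{-m}\partial_jG(q))+\sigma^j\gamma'\big)\geq v_A(\gamma').
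\]
By~\eqref{eq:powers}, a ball in $B$ not covered by~\ref{reg1} has radius $\gamma+\dv x^{-c}$ with $c\in C$.
So~\ref{reg2} follows from Lemma~\ref{lem:lattice}\ref{lat2}.
\end{proof}

\section{Extending embeddings}\label{sec:emb}
Throughout this section $L$ is a second shift field, and $\rho\colon\dot K\to\dot L$ is an embedding of logarithmic $H$-fields, preserving the valuation.
It preserves the restricted exponential, so it is a $T_0$-embedding.
We use $x$ and $\xi$ also for the corresponding elements of $L$.

Let $E$ be a $T_0$-subfield of $K$ containing $x$.
A $T_0$-embedding $\iota\colon E\to L$ \textbf{lies over $\rho$} if $\iota x=x$ and, for each $f\in E\cap\dO$, the element $\iota f$ lies in $\dO_L$ and has residue $\rho\dot f$.
Then $\iota$ preserves both $\dO$ and $\preceq$.
We call $\iota$ \textbf{admissible} if it is a log-embedding over $\rho$, $\sigma E\subseteq E$, and $\iota\sigma=\sigma\iota$.
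Our goal is the following theorem, which contains Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:AKE}
Suppose $K$ and $L$ are $\sigma$-henselian and $L$ is $|K|^+$-saturated.
Then every admissible embedding $E\to L$ extends to an admissible embedding $K\to L$.
\end{theorem}

\subsection{Residue field extensions}
The first three lemmas do not use the action of $\sigma$.

\begin{lemma}\label{lem:gauss}
Let $\iota\colon E\to L$ lie over $\rho$.
Let $a\in\dO$ with $\dot a\notin\dot E$, and let $a^*\in\dO_L$ have residue $\rho\dot a$.
Then $\iota$ extends to a $T_0$-embedding of $E\langle a\rangle$ over $\rho$ with $a\mapsto a^*$.
\end{lemma}
\begin{proof}
The element $a^*$ realizes the image of the cut of $a$, which gives a $T_0$-embedding $\iota'$.
Take a $T_0$-subfield $k\subseteq E\cap\dO$ that maps onto $\dot E$.
By Fact~\ref{fact:convex}\ref{cv1} and~\ref{cv4}, the fields $k\langle a\rangle$ and $(\iota k)\langle a^*\rangle$ are contained in $\dO$ and $\dO_L$, and the residue maps are $T_0$-embeddings on them.
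So $\iota'f$ has residue $\rho\dot f$ for all $f\in k\langle a\rangle$.
By Fact~\ref{fact:convex}\ref{cv4}, every element of $E\langle a\rangle\cap\dO$ differs from an element of $k\langle a\rangle$ by at most an element of $E\cap\doo$.
Hence $\iota'$ lies over $\rho$.
\end{proof}

\begin{lemma}\label{lem:expover}
If the log-embedding $\iota$ in Lemma~\ref{lem:exp} lies over $\rho$, then so does its extension to $E\langle u\rangle$.
\end{lemma}
\begin{proof}
Suppose first that $\dv u\in\dG_E$.
Dividing $u$ by an element of $E^>$, we arrange that $u$ is a unit, so $g\prec\xi$.
Since $w_0u\notin w_0(E^\times)$, we have $\dot u\notin\dot E$.
The unit $\exp\iota g$ has residue $\rho\dot u$, because both have logarithm $\rho\dot g$.
So Lemma~\ref{lem:gauss} applies.

If $\dv u\notin\dG_E$, then $E\langle u\rangle$ has residue field $\dot E$, and we need only show that each nonzero $f\in E\langle u\rangle\cap\doo$ is sent into $\doo_L$.
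By Fact~\ref{fact:convex}\ref{cv3}, there is $h\in E$ with $|f|\leq\exp h$ and $\dv f=\dv\exp h$.
Then $h<0$ and $h\succeq\xi$.
The same holds for $\iota h$, so $\exp\iota h\in\doo_L$.
\end{proof}

Call a log-subfield $E\ni x$ \textbf{plain} if $\exp g\in E$ for all $g\in E$ with $g\prec\xi$.
Let $E[a]$ be the smallest plain subfield of $K$ containing $E$ and $a$.

\begin{lemma}\label{lem:plain}
Let $E$ be plain and let $\iota\colon E\to L$ be a log-embedding over $\rho$.
Let $a\in\dO$ with $\dot a\notin\dot E$, and let $a^*\in\dO_L$ have residue $\rho\dot a$.
Then $\iota$ extends uniquely to a log-embedding of $E[a]$ over $\rho$ with $a\mapsto a^*$.
Moreover, $E[a]$ is obtained from $E\langle a\rangle$ by repeatedly adjoining logarithms of positive units and exponentials of elements $\prec\xi$, and taking $T_0$-definable closures.
\end{lemma}
\begin{proof}
We define a finite or infinite sequence $a_0:=a,a_1,\ldots$ in $\dO$ with $\dot a_n\notin\dot E$.
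Given $a_n$, stop if $w_0(a_n-b)\in w_0(E^\times)$ for all $b\in E$.
Otherwise choose $b_n\in E$ such that $t_n:=a_n-b_n$ has value $w_0t_n\notin w_0(E^\times)$.
Then
\begin{equation}\label{eq:best}
w_0(a_n-b)\leq w_0t_n\quad\text{for all }b\in E.
\end{equation}
Taking $b=0$ shows that $t_n,b_n\in\dO$, so $t_n$ is a unit.
Put $a_{n+1}:=\log|t_n|\prec\xi$.
If $a_{n+1}-e$ were finite for some $e\in E$, then $e\prec\xi$, so $\exp e\in E$ and $w_0t_n=w_0\exp e$, a contradiction.
In particular, $\dot a_{n+1}\notin\dot E$.
It also follows that $w_0t_n<0$ for $n\geq1$, and then~\eqref{eq:best} gives
\[
w_0t_n<w_0a_{n+1}\leq w_0t_{n+1}\qquad(n\geq1),
\]
whenever these terms are defined.

The values $w_0t_n$ are $\Q$-linearly independent over $w_0(E^\times)$.
For suppose $w_0t_n=w_0e+\sum_{i>n}q_iw_0t_i$ with $e\in E^>$ and $q_i\in\Q$.
Some $q_i$ is nonzero, so $t_{n+1}$ is defined.
Taking logarithms, $a_{n+1}-\log e-\sum_{i>n}q_ia_{i+1}$ is finite.
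Hence $w_0(a_{n+1}-\log e)>w_0t_{n+1}$, contradicting~\eqref{eq:best}.

Let $a_N$ be defined.
By Fact~\ref{fact:convex}\ref{cv2},\ref{cv3} and downward induction on $n<N$, the $w_0$-value group of $E\langle a_{n+1},\ldots,a_N\rangle$ is spanned over $w_0(E^\times)$ by those $w_0t_i$ with $n<i\leq N$ that are defined.
It does not contain $w_0t_n$, so $\dot t_n$ is not in the residue field of $E\langle a_{n+1},\ldots,a_N\rangle$.
Thus $\dot a_0,\ldots,\dot a_N$ are $T_0$-independent over $\dot E$.

Put $a_0^*:=a^*$ and $a^*_{n+1}:=\log|a_n^*-\iota b_n|$, so $a_n^*$ has residue $\rho\dot a_n$.
Repeated use of Lemma~\ref{lem:gauss} extends $\iota$ over $\rho$ to $E\langle a_0,a_1,\ldots\rangle$, with $a_n\mapsto a_n^*$.
This is a log-embedding by Remark~\ref{rem:logtest}.
Now adjoin exponentials of elements $\prec\xi$, using Lemma~\ref{lem:expover}, until the field is plain.
Uniqueness is clear.
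\end{proof}

The next lemma lifts differential equations from $\dot K$ to difference equations in $K$.

\begin{lemma}\label{lem:lift}
Let $K$ be $\sigma$-henselian, $E$ plain, $a\in\dO$, and $m\geq1$.
Put $a_i:=\delta^i(a)$, $E_0:=E$, $E_{i+1}:=E_i[a_i]$, and $\vec a:=(a_0,\ldots,a_{m-1})$.
Suppose $\dot a_i\notin\dot E_i$ for $i<m$, and let $F$ be a function, $T$-definable over $E$, with $F(\vec a)\in E_m\cap(a_m+\doo)$.
Then there is $y\in a+\doo$ with
\[
\delta^m(y)=F\big(y,\delta(y),\ldots,\delta^{m-1}(y)\big).
\]
\end{lemma}
\begin{proof}
Let $U:=\vec a+\doo^m$ and $p\in U$.
Apply Lemmas~\ref{lem:plain} and~\ref{lem:expover} with $L=K$ and $\rho=\mathrm{id}$.
We obtain a $T$-elementary map over $E$, defined on the $T$-definable closure of $E_m$, that sends $\vec a$ to $p$ and induces the identity on residues.
So all points of the open set $U$ have the same $T$-type over $E$.
Hence every function $H$ on $K^m$ that is $T$-definable over $E$ is $C^2$ on $U$, and
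\begin{equation}\label{eq:const}
H(\vec a)\in\dO\quad\Longrightarrow\quad H(U)\subseteq H(\vec a)+\doo.
\end{equation}

We claim that $H(\vec a)\in\dO$ implies $\partial_iH(\vec a)\in\dO$.
Otherwise $|\partial_iH|>1$ on $U$, and~\eqref{eq:const} applied to $\xi/\log|\partial_iH|$ gives $c\in C^>$ with $|\partial_iH|\geq x^c$ on $U$.
Moving the $i$th coordinate of $\vec a$ by $x^{-c}$ then changes $H$ by at least $1$, contradicting~\eqref{eq:const}.
Thus the first and second partial derivatives of $F$ take values in $\dO$ on $U$, with constant residues.

Next, $F$ agrees on $U$ with a function that is $T_0$-definable with parameters in $K$.
Indeed, by Lemma~\ref{lem:plain}, $F(\vec a)$ is the value of a term built from functions $T_0$-definable over $E$, logarithms applied at $\vec a$ to positive units, and exponentials applied at $\vec a$ to elements $\prec\xi$.
This term equals $F$ on $U$.
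By~\eqref{eq:const}, the argument of each logarithm stays in one coset of $1+\doo$ on $U$, and the argument of each exponential stays in one coset of $\doo$.
On such cosets $\log$ and $\exp$ agree with $T_0$-definable functions.
So we may assume that $F$ is $T_0$-definable with parameters in $K$.

View the $\delta^i$ as linear forms on $K^{m+1}$ and put
\[
G(p):=\delta^m(p)-F\big(\delta^0(p),\ldots,\delta^{m-1}(p)\big).
\]
Choose $c\in C^>$ with $|G[a]|\leq x^{-c}$, and let $\gamma:=\dv x^{-c}$ and $B:=B(a,\gamma)$.
The forms $\delta^0,\ldots,\delta^{m-1}$ map $B^{(m)}$ into $U$, and on $B^{(m)}$ we have $dG=\delta^m-\sum_{i<m}(\partial_iF)\delta^i$.
With $A:=dG(Ja)$, this gives $v_A(0)=0<v_{dG(p)-A}(0)$ for $p\in B^{(m)}$.
By Lemma~\ref{lem:lattice}\ref{lat2}, $G$ is quasilinear on $B$ and $v_A(\gamma)=\gamma\leq\dv G[a]$.
The description of the coefficients of $\delta^i$ gives $\dv\partial_jG=\dv x^m$ and $\partial_i\partial_jG\in x^{2m}\dO$ on $B^{(m)}$, so (R) holds.
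By Lemma~\ref{lem:regular}, $G$ is regular on $B$, and $\sigma$-henselianity provides $y$.
\end{proof}

\begin{proposition}\label{prop:res}
Let $K$ and $L$ be $\sigma$-henselian, let $E$ be plain with $\dot E\neq\dot K$, and let $\iota\colon E\to L$ be admissible.
Then $\iota$ has a proper admissible extension.
\end{proposition}
\begin{proof}
Take $a\in\dO$ with $\dot a\notin\dot E$ and $a^*\in\dO_L$ with residue $\rho\dot a$, and define $a_i$ and $E_i$ as above.
Since $\rho$ respects the derivations, $\delta^i(a^*)$ has residue $\rho\dot a_i$.
If $\dot a_i\notin\dot E_i$ for all $i$, then Lemma~\ref{lem:plain} extends $\iota$ to $\bigcup_iE_i$ with $a_i\mapsto\delta^i(a^*)$.
This extension is admissible:\ the identity $\sigma f=f+x^{-1}\delta(f)$ handles the generators $a_i$, and $\sigma$ commutes with the operations that generate a plain subfield.

Otherwise let $m$ be least with $\dot a_m\in\dot E_m$, and choose $F$ as in Lemma~\ref{lem:lift}.
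Lemma~\ref{lem:plain} extends $\iota$ to $E_m$ with $a_i\mapsto\delta^i(a^*)$ for $i<m$.
This map is $T$-elementary and lies over $\rho$, so the hypotheses of Lemma~\ref{lem:lift} also hold for $\iota E$, $a^*$, and the image of $F$ in $L$.
Let $y\in a+\doo$ and $y^*\in a^*+\doo_L$ be the resulting solutions.
By Lemma~\ref{lem:plain} there are log-embeddings $E_m\to K$ over $\mathrm{id}$ and $E_m\to L$ over $\rho$, extending $\mathrm{id}_E$ and $\iota$, that send $a_i$ to $\delta^i(y)$ and to $\delta^i(y^*)$ for $i<m$.
They send $F(\vec a)$ to $\delta^m(y)$ and to $\delta^m(y^*)$.
The inverse of the first followed by the second is admissible, as before.
\end{proof}

\subsection{Immediate extensions}

\begin{proposition}\label{prop:imm}
Let $K$ and $L$ be $\sigma$-henselian, with $L$ being $|K|^+$-saturated.
Let $\iota\colon E\to L$ be admissible, with $\sigma E=E$ and $\dot E=\dot K$.
Suppose there is $a\in K\setminus E$ with $\dv(a-b)\in\dG_E$ for all $b\in E$.
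Then $\iota$ has a proper admissible extension.
\end{proposition}
\begin{proof}
In this proof, \emph{definable} means $T_0$-definable over $E$.
Let $\cN$ be the chain of balls with center in $E$ and radius in $\dG_E$ that contain $a$.
Since $\dot E=\dot K$, every approximation to $a$ in $E$ can be improved.
So $\cN$ has no smallest member, and $\bigcap\cN$ contains no element of $E$.
For $B\in\cN$, let $\iota B$ be the corresponding ball in $L$.
By saturation, some $a^*\in L$ lies in every $\iota B$.

Put $E_n:=E\langle a,\sigma a,\ldots,\sigma^{n-1}a\rangle$.
Call $n\geq1$ \emph{good} if $\dG_{E_n}=\dG_E$ and every definable subset of $K^n$ that contains $J_{n-1}a$ contains $B^{(n-1)}$ for some $B\in\cN$.
We also declare $0$ to be good.
If $n\geq1$ is good and $h$ is a definable function on $K^n$, then $h(J_{n-1}a)$ is zero or lies in $e(1+\doo)$ for some $e\in E^\times$.
Hence:
\begin{itemize}
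\item[($*$)] For some $B\in\cN$, the function $h$ is $C^2$ on $B^{(n-1)}$, and on this box either $h=0$ or $|h/e-1|\leq\epsilon$, for fixed $e\in E^\times$ and $\epsilon\in E\cap\doo$.
\end{itemize}
The box of a ball in $\cN$ is defined in $(K,\dO)$ with parameters from $E$, so Fact~\ref{fact:convex}\ref{cv5} transfers such statements to $L$.
Thus, if $n$ is good, $y\in\bigcap\cN$, and $y^*$ lies in every $\iota B$, then $\iota$ extends to a $T_0$-embedding
\begin{equation}\label{eq:immemb}
E\langle y,\ldots,\sigma^{n-1}y\rangle\to L,\qquad\sigma^iy\mapsto\sigma^iy^*.
\end{equation}
By ($*$) and Remark~\ref{rem:logtest}, this is a log-embedding over $\rho$.
If every $n$ is good, then the union of these maps for $y=a$ and $y^*=a^*$ is admissible, and we are done.

Let $n$ be good.
For $B\in\cN$, let $I_B$ be the set of $t\in K$ with $(a,\ldots,\sigma^{n-1}a,t)\in B^{(n)}$.
By Lemma~\ref{lem:lattice}\ref{lat1}, $I_B$ is a ball with center in $E_n$, and it contains $\sigma^na$.

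\medskip\noindent
\textbf{Claim 1.} \emph{If no element of $E_n$ lies in every $I_B$, then $n+1$ is good.}

\smallskip
Given $e\in E_n$, take $B$ with $e\notin I_B$ and a center $e'\in E_n$ of $I_B$.
Then $\dv(\sigma^na-e)=\dv(e'-e)\in\dG_E$.
So $\dG_{E_{n+1}}=\dG_E$ by Fact~\ref{fact:convex}\ref{cv2}.

Now let $X\ni J_na$ be definable.
The fiber of $X$ over $(a,\ldots,\sigma^{n-1}a)$ contains an interval around $\sigma^na\notin E_n$ with endpoints in $E_n\cup\{\pm\infty\}$, so it contains some $I_B$.
Let $B$ have radius $\dv z$ with $z\in E$, and take $B_1\subsetneq B$ in $\cN$ with center $b_1\in E$.
The definable set
\[
P:=J_nb_1+\sum_{i\leq n}[-1,1]\cdot J_n(z\xi^i)
\]
satisfies $B_1^{(n)}\subseteq P\subseteq B^{(n)}$.
If $n=0$, we are done.
Otherwise, the set of $p\in K^n$ over which the fiber of $P$ lies in the fiber of $X$ is definable and contains $J_{n-1}a$.
So it contains $B_2^{(n-1)}$ for some $B_2\subseteq B_1$ in $\cN$, and then $B_2^{(n)}\subseteq X$.
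This proves the claim.

\medskip
We may therefore assume that there are a good $m$ and a definable function $F$ on $K^m$ such that $F(J_{m-1}a)$ lies in every $I_B$.
Here $m\geq1$, since $E\cap\bigcap\cN=\emptyset$.
Put
\[
G(p):=p_m-F(p_0,\ldots,p_{m-1}).
\]
Then $G$ has a zero in $B^{(m)}$ for every $B\in\cN$.
We also write $G$ for the corresponding function on $L^{m+1}$.

\medskip\noindent
\textbf{Claim 2.} \emph{There is $B\in\cN$ such that $G$ is regular on $B$ and on $\iota B$.}

\smallskip
By ($*$), take $B_0\in\cN$ such that on $B_0^{(m-1)}$ the function $F$ is $C^2$ and each of its first and second partial derivatives has constant value under $\dv$.
Let $B_0$ have radius $\gamma_0=\dv z$ with $z\in E$.
By Lemma~\ref{lem:lattice}\ref{lat3}, adding $x^{-m}\sigma^i(z)$ to the $i$th coordinate preserves this box.
So the mean value theorem for $\partial_jF$ gives
\[
\dv\big(x^{-m}\sigma^i(z)\,\partial_i\partial_jF\big)\geq\dv(\partial_jF)\qquad(i,j<m).
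\]
As $\partial_mG=1$, condition (R) holds on $B_0$.
By Fact~\ref{fact:convex}\ref{cv5}, it holds on $\iota B_0$ as well.
If some $B\in\cN$ has radius greater than $\gamma_0+\dv x^{-2m}$, we finish by Lemma~\ref{lem:regular}\ref{reg1}.

Otherwise, every $B\subseteq B_0$ in $\cN$ has radius $\gamma_0+\dv x^{-c}$ for some $c\in C$.
The functions $p\mapsto dG(p)(J_m(z\xi^i))$ for $i\leq m$ are definable and do not depend on $p_m$.
Choose $B\subseteq B_0$ in $\cN$ on which ($*$) holds for all of them.
Since the $J_m(z\xi^i)$ form a basis of $\Lambda_{\gamma_0}$, we get
\[
v_{dG(p)-dG(q)}(\gamma_0)>v_{dG(q)}(\gamma_0)\quad\text{for }p,q\in B^{(m)}.
\]
By Lemma~\ref{lem:lattice}\ref{lat2}, $G$ is quasilinear on $B$.
By Fact~\ref{fact:convex}\ref{cv5}, it is quasilinear on $\iota B$.
Lemma~\ref{lem:regular}\ref{reg2} now proves the claim.

\medskip
Let $B$ be as in Claim~2 and put $A:=dG(J_ma)$.
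If $B'\subseteq B$ is in $\cN$ and has radius $\gamma'$, then $G$ has a zero in the box of $B'$, so $\dv G[a]\geq v_A(\gamma')$ by~\eqref{eq:mvt}.
If $G[a]=0$, put $y:=a$.
Otherwise Lemma~\ref{lem:lattice}\ref{lat4} gives $\gamma$ with $v_A(\gamma)=\dv G[a]$, and $\gamma\geq\gamma'$ for all these $\gamma'$.
So $B(a,\gamma)\subseteq\bigcap\cN$, and $\sigma$-henselianity gives $y\in B(a,\gamma)$ with $G[y]=0$.

The existence of a zero of $G$ in each box also transfers to $L$.
So the same argument, applied to $a^*$, gives $y^*$ in every $\iota B'$ with $G[y^*]=0$.
For these $y,y^*$ and $n=m$, the map~\eqref{eq:immemb} is defined at $\sigma^my$ and sends it to $\sigma^my^*$.
It is therefore admissible, and $y\notin E$.
\end{proof}

\subsection{Value group extensions}
This is the only place where~\ref{S3} is used.

\begin{proposition}\label{prop:val}
Let $\iota\colon E\to L$ be admissible, with $\sigma E=E$ and $\exp E\subseteq E$.
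Let $a_n\in K\setminus E$ and $b_n\in E$ satisfy
\[
\dv(a_n-b_n)\notin\dG_E,\qquad a_{n+1}=\log|a_n-b_n|\qquad\text{for all }n.
\]
If $a^*\in L$ realizes the image of the cut of $a_0$ over $E$, then $\iota$ has an admissible extension with $a_0\mapsto a^*$.
\end{proposition}
\begin{proof}
Put $t_n:=a_n-b_n$, so that
\begin{equation}\label{eq:nested}
|t_n|=\exp(b_{n+1})\exp(t_{n+1}).
\end{equation}
Let $n\geq1$.
By~\eqref{eq:nested}, $t_n\notin\doo$, and $t_n$ is not a unit, so $t_n\notin\dO$.
Since $\dv t_{n+1}\neq\dv b_{n+1}$, we have $|t_{n+1}|\leq2|a_{n+1}|$.
This is the first of the inequalities
\begin{equation}\label{eq:growth}
|t_{n+1}|\leq2\log|t_n|,\qquad|t_n|>\exp(x^2)\qquad(n\geq1),
\end{equation}
and the second follows by applying the first three times, starting from $t_{n+3}\notin\dO$.

By o-minimality of $T$, the map $\iota$ extends to a $T$-elementary map with $a_0\mapsto a^*$.
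Let $t_n^*$ be the image of $t_n$.
Then~\eqref{eq:nested} and~\eqref{eq:growth} hold for the $t_n^*$ as well, and $\sigma^it_n^*$ realizes the image of the cut of $\sigma^it_n$ for each $i\in\Z$.

Let $n\geq1$.
As $\log|t_n|\succ x$, Lemma~\ref{lem:stolz} and~\ref{S1} give $\Delta\log|t_n|>C$, so $t_n\prec\sigma t_n$.
Applying~\ref{S1} and~\ref{S3} to $\log|t_n|$ gives $|\sigma^it_{n+1}|\leq2|t_n|$ for all $i\in\Z$, and hence $\sigma^it_{n+1}\prec\sigma^{i+1}t_{n+1}\preceq t_n$.
Therefore, for $n,n'\geq1$ and $i,i'\in\Z$,
\[
\sigma^it_n\prec\sigma^{i'}t_{n'}\quad\Longleftrightarrow\quad n>n',\text{ or }n=n'\text{ and }i<i'.
\]
We used only~\eqref{eq:growth}, so the same holds for the $t_n^*$.

Consider a finite sum and its counterpart in $L$,
\[
s=e+\sum_{n\geq1,\,i\in\Z}q_{n,i}\sigma^it_n,\qquad s^*=\iota e+\sum_{n\geq1,\,i\in\Z}q_{n,i}\sigma^it_n^*\qquad(e\in E,\ q_{n,i}\in\Q).
\]
Suppose some $q_{n,i}$ is nonzero.
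Among the terms $q_{n,i}\sigma^it_n$ there is a dominant one $t$, and the corresponding term $t^*$ is dominant in $L$.
Since $\dv t\notin\dG_E$, either $|t|>3|e|$ or $|e|>3|t|$, and the same alternative holds for $t^*$ and $\iota e$.
It follows that
\begin{equation}\label{eq:signs}
s\text{ and }s^*\text{ have the same sign},\qquad|s|>x,\qquad|s^*|>x.
\end{equation}

In particular, the values $\dv\exp(\sigma^it_n)$ for $n\geq1$ and $i\in\Z$ are $\Q$-linearly independent over $\dG_E$.
Let $E'$ be the $T_0$-subfield generated over $E$ by the elements $\exp(\sigma^it_n)$.
Adjoin them one at a time.
By Fact~\ref{fact:convex}\ref{cv3}, at each stage the residue field is $\dot E$, and every positive element lies in $\exp(s)(1+\doo)$ for a sum $s$ involving only the generators adjoined so far.
So~\eqref{eq:signs} shows that the cut of the next generator is carried to the cut of $\exp(\sigma^it_n^*)$.
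We obtain a $T_0$-embedding $\iota'\colon E'\to L$ extending $\iota$ with $\exp s\mapsto\exp s^*$.

By~\eqref{eq:nested}, $\sigma^it_n\in E'$ and $\iota'(\sigma^it_n)=\sigma^it_n^*$ for all $n\geq0$.
Thus $\iota'a_0=a^*$, and $\iota'$ is a log-embedding by Remark~\ref{rem:logtest}.
It commutes with $\sigma$, which permutes the generators.
Each element of $E'\cap\doo$ is bounded by an element of $E\cap\doo$ or by some $\exp s$ with $s\notin E$ and $s<0$.
In the latter case $s^*<-x$.
So $\iota'$ lies over $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AKE}]
By Zorn's lemma we may assume that $\iota\colon E\to L$ has no proper admissible extension.
Lemma~\ref{lem:expover} extends $\iota$ admissibly to the $T$-definable closure of $E$, so $\exp E\subseteq E$.
Since $\sigma$ induces the identity on $\dot K$ and $\dot L$, the extension $\sigma^{-1}\iota\sigma$ of $\iota$ to $\sigma^{-1}E$ is admissible, so $\sigma E=E$.
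By Proposition~\ref{prop:res}, $\dot E=\dot K$.
By Proposition~\ref{prop:imm}, for each $a\in K\setminus E$ there is $b\in E$ with $\dv(a-b)\notin\dG_E$, and then $\log|a-b|\notin E$.
If $E\neq K$, this produces sequences as in Proposition~\ref{prop:val}, and saturation provides $a^*$.
This contradicts maximality.
\end{proof}

\section{A model complete theory of shift fields}\label{sec:mc}
We view shift fields as structures in the language $\{0,1,+,-,\cdot,\leq,\preceq,\exp,\sigma\}$.
Let $\Tsh$ be the theory of $\sigma$-henselian shift fields $K$ such that $\dot K$ is $\omega$-free and newtonian.
This is a first-order theory because $\dot K$ is interpretable in $K$.
If $E\subseteq K$ is an extension of shift fields in this language, then $\dO_E=\dO\cap E$, so $\dot E$ is a logarithmic $H$-subfield of $\dot K$.

\begin{theorem}\label{thm:mc}
$\Tsh$ is model complete.
Two models of $\Tsh$ are elementarily equivalent over any common shift subfield $E$ for which $\dot E$ is $\omega$-free.
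\end{theorem}
\begin{proof}
Let $K,L\models\Tsh$ have such a common subfield $E$, and let $L$ be $|K|^+$-saturated.
Choose $x\in E$.
By Lemma~\ref{lem:residue} and Proposition~\ref{prop:flat}\ref{flat1}, $\dot K$ and $\dot L$ are elementarily equivalent over $\dot E$.
By saturation there is an embedding $\rho\colon\dot K\to\dot L$ over $\dot E$.
The inclusion $E\to L$ is admissible, so Theorem~\ref{thm:AKE} embeds $K$ into $L$ over $E$.

Taking $E\models\Tsh$ and $L$ an elementary extension of $E$ shows that $E$ is existentially closed in $K$.
So $\Tsh$ is model complete by Robinson's test.
The embedding above is then elementary for every $E$, which gives the second claim.
\end{proof}

\subsection{Definable sets}
Let $K\models\Tsh$, let $K^*$ be a $|K|^+$-saturated elementary extension of $K$, and let $L$ be a $|K^*|^+$-saturated elementary extension of $K^*$.
We apply Section~\ref{sec:emb} to $K^*$ and $L$, with $E=K$.

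\begin{corollary}\label{cor:infty}
If $X\subseteq K$ is definable with parameters, then $X$ or $K\setminus X$ contains an interval $(a,+\infty)$.
\end{corollary}
\begin{proof}
It suffices to show that any $a_0,a^*\in K^*$ with $a_0,a^*>K$ have the same type over $K$.
The iterated logarithms $a_n$ of $a_0$ are all greater than $K$, so $\dv a_n\notin\dG_K$.
Apply Proposition~\ref{prop:val} with $b_n=0$ and $\rho$ the inclusion, and then Theorem~\ref{thm:AKE}.
This gives an embedding $K^*\to L$ over $K$ with $a_0\mapsto a^*$, which is elementary by Theorem~\ref{thm:mc}.
\end{proof}

\begin{corollary}\label{cor:constants}
Every subset of $C^n$ that is definable with parameters in $K$ is definable in the exponential field $C$.
\end{corollary}
\begin{proof}
By compactness, it suffices to show that tuples $c,c^*$ from the fixed field of $K^*$ with the same $T$-type over $C$ have the same type over $K$.
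By Proposition~\ref{prop:flat}\ref{flat2}, they have the same type over $\dot K$ in $\dot K^*$.
So there is an elementary embedding $\rho\colon\dot K^*\to\dot L$ over $\dot K$ with $c\mapsto c^*$.
Theorem~\ref{thm:AKE} lifts $\rho$ to an embedding $K^*\to L$ over $K$, which is elementary.
It sends $c$ to a tuple fixed by $\sigma$ with residue $c^*$, that is, to $c^*$.
\end{proof}

\section{Transseries}\label{sec:T}
We use the following standard facts about $\T$; see~\cite{DMM01} and~\cite[Appendix~A]{ADH17}.
Put $\ell_0:=x$ and $\ell_{n+1}:=\log\ell_n$.
For $g>\R$, the map $f\mapsto f\circ g$ is an automorphism of the exponential field $\T$ that commutes with infinite sums.
For $f>\R$ and large $n$, the $n$th iterated logarithm of $f$ differs from some $\ell_k$ by an infinitesimal.
For $f>\R$, the map $g\mapsto f\circ g$ is strictly increasing~\cite{Edg09,Man26}.

It follows that $\sigma$ has fixed field $\R$ and that $\T_\sigma$ is a shift field.
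For~\ref{S3}, note that for large $n$ the $n$th iterated logarithms of $f$ and of its shifts differ by infinitesimals from the same $\ell_k$.

\subsection{The residue field}

\begin{lemma}\label{lem:Tres}
$\dot\T$ is $\omega$-free and newtonian.
\end{lemma}
\begin{proof}
Let $\mathbb S$ be the field of transseries all of whose monomials are units, so $\dO=\mathbb S\oplus\doo$.
This is the image of the differential field $\T^\flat$ of flat transseries~\cite[Section~2]{ADH26} under composition with $\log x$.
So $\mathbb S$ is an $H$-subfield of $\T$ for the derivation $x\frac{d}{dx}$, and this derivation preserves $\doo$.
By Taylor's formula~\cite[Theorem~B]{Man26}, $\delta(f)-x\frac{df}{dx}\in\doo$ for $f\in\dO$.
Hence $\dot\T\cong\mathbb S$ as $H$-fields.

With this derivation $\T$ is $\omega$-free and newtonian~\cite[Corollary~15.0.2]{ADH17}.
As $\mathbb S$ contains $\ell_n$ for all $n\geq1$, the set $\Gamma_{\mathbb S}^<$ is cofinal in $\Gamma_\T^<$.
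So $\mathbb S$ is $\omega$-free by Fact~\ref{fact:ADH}\ref{adh2}.
By cofinality, a differential polynomial over $\mathbb S$ of Newton degree $1$ still has Newton degree $1$ over $\T$, so it has a zero in $\cO$.
The projection $\dO\to\mathbb S$ is a differential ring morphism and sends this to a zero in $\cO\cap\mathbb S$.
Thus $\mathbb S$ is newtonian.
\end{proof}

\subsection{Resonances}
Since $\T$ is not spherically complete, Newton's method has to be run in a Hahn subfield, and some steps may force us to enlarge that subfield.
The same difficulty arises in~\cite[Chapter~15]{ADH17}.
The next lemma bounds the number of such steps.

Let $A\in K[\sigma]$ and $z\in K$ be nonzero, and write $Az=\sum_ib_i\delta^i$, so $b_0=A(z)$.
Call $z$ \textbf{resonant} for $A$ if $b_0\prec b_i$ for some $i$.
The operators $\sum_ic_i\delta^i$ with all $c_i\in\cO$ form a ring $\cO[\delta]$, and $z$ is nonresonant if and only if $Az\in A(z)\cO[\delta]$.

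\begin{lemma}\label{lem:resonant}
If $A\neq0$ has order at most $m$, then the elements that are resonant for $A$ have at most $m$ distinct values under $\dv$.
\end{lemma}
\begin{proof}
We use induction on $m$; the case $m=0$ is clear.
Let $z_0,\ldots,z_k$ be resonant with distinct values, indexed so that $|A(z_0)/z_0|$ is least.
Put $A':=A-A(z_0)/z_0$.
The operators $A'z_i$ and $Az_i$ differ only in the coefficient of $\delta^0$, and $A'(z_i)\preceq A(z_i)$.
So each $z_i$ is resonant for $A'$.
Since $A'(z_0)=0$, we have $A'z_0=A''\delta$ with $A''\neq0$ of order less than $m$.

For $i\geq1$, put $f_i:=z_i/z_0$ and $g_i:=\delta(f_i)$.
As $f_i$ is not a unit, Lemma~\ref{lem:residue}\ref{res1} gives
\[
\delta f_i=g_i(1+e_i\delta),\qquad e_i:=\sigma(f_i)/g_i\in\cO.
\]
Thus $\dv g_i=v_\delta(\dv f_i)$, so the values $\dv g_i$ are distinct.
Moreover $A'z_i=(A''g_i)(1+e_i\delta)$ and $A'(z_i)=A''(g_i)$.
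If $g_i$ were nonresonant for $A''$, then $z_i$ would be nonresonant for $A'$.
So $k\leq m-1$ by induction.
\end{proof}

We now describe the Hahn subfields.
Given $d\geq1$, put
\[
\fM_0:=\ell_0^\R\cdots\ell_d^\R,\qquad M_n:=\R[[\fM_n]],\qquad\fM_{n+1}:=\fM_0\cdot\exp(M_n^\succ),
\]
where $M_n^\succ$ consists of the purely infinite series in $M_n$.
By the construction of $\T$, every finite subset of $\T$ lies in such a field $M_n\subseteq\T$ for some $d$ and $n$.
These fields are $T_0$-subfields of $\T$~\cite[Section~2]{DMM94}.
We have $\sigma^{\pm1}M_0\subseteq M_0$ and $\exp M_n\subseteq M_{n+1}$, so $\sigma M_n=M_n$ by induction.
Each $M_n$ is spherically complete for $\dv$, and $\dot M_n$ is again a Hahn field.

\begin{proposition}\label{prop:Thensel}
$\T_\sigma$ is $\sigma$-henselian.
\end{proposition}
\begin{proof}
Let $G$ be regular on $B=B(b,\gamma_0)$ with $\dv G[b]\geq v_{dG(Jb)}(\gamma_0)$, and suppose $G[y]\neq0$ for all $y\in B$.
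For $y\in B$, put $A_y:=dG(Jy)$, define $\gamma_y$ by $v_{A_y}(\gamma_y)=\dv G[y]$, and put $B_y:=B(y,\gamma_y)$.
By~\eqref{eq:mvt}, we have $B_y\subseteq B$ for $y\in B$, and $B_{y'}\subseteq B_y$ for $y'\in B_y$.

Let $r(y)$ be the number of values $\dv z$ with $\gamma_0\leq\dv z<\gamma_y$ and $z$ resonant for $A_y$.
By Lemma~\ref{lem:resonant}, $r(y)\leq m$.
Suppose $y'\in B_y$ and $z$ is resonant for $A_y$ with $\gamma_0\leq\dv z\leq\gamma_y$.
Since $G$ is quasilinear on $B(y,\dv z)\ni y'$, the coefficients of $A_{y'}z-A_yz$ in the basis $(\delta^i)$ are $\prec$ the largest coefficient of $A_yz$.
So $z$ is resonant for $A_{y'}$.
In particular, $r(y')\geq r(y)$.

Choose $y_0\in B$ with $r(y_0)$ maximal, and a Hahn field $M$ as above containing $y_0$ and the parameters of $G$.
For $y\in M\cap B$, both $G[y]$ and the coefficients of $A_y$ lie in $M$, and the proof of Lemma~\ref{lem:lattice}\ref{lat4} shows that $\gamma_y\in\dG_M$.
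By spherical completeness and Zorn's lemma, there is a minimal ball among the $B_y$ with $y\in M\cap B_{y_0}$.
Fix such a $y$, take $z\in M$ with $\dv z=\gamma_y$, and write
\[
A_yz=-G[y]\sum_ib_i\delta^i,\qquad b_i\in M,\quad\min_i\dv b_i=0.
\]
Suppose $u\in\dO$ satisfies
\begin{equation}\label{eq:linear}
\sum_i\dot b_i\,\dot u^{(i)}=1.
\end{equation}
Then $y':=y+zu\in B_y$ has $\dv G[y']>\dv G[y]$ by~\eqref{eq:mvt}, and so $\gamma_{y'}>\gamma_y$.

If $z$ is nonresonant for $A_y$, then $\dot b_0\neq0$ and $\dot b_i\preceq\dot b_0$ for all $i$.
As $f'\prec f$ for all nonzero $f\in\dot M$, the map $f\mapsto\dot b_0^{-1}(1-\sum_{i\geq1}\dot b_if^{(i)})$ is contractive on the Hahn field $\dot M$.
It therefore has a fixed point~\cite[Section~2.2]{ADH17}.
So~\eqref{eq:linear} has a solution $u\in M$, contradicting the minimality of $B_y$.

Thus $z$ is resonant for $A_y$.
By Lemma~\ref{lem:Tres} and Fact~\ref{fact:ADH}\ref{adh3}, the equation~\eqref{eq:linear} has a solution $u\in\T$.
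For the resulting $y'$, the value $\gamma_y$ is counted by $r(y')$ but not by $r(y)$.
Hence $r(y')>r(y)\geq r(y_0)$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:main}
The theory of $\T_\sigma$ is model complete and is axiomatized by $\Tsh$.
It is Turing equivalent to the theory of $\R_{\exp}$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:Tres} and Proposition~\ref{prop:Thensel}, $\T_\sigma\models\Tsh$.
Let $K\models\Tsh$ and let $E$ be the $T$-definable closure of $x$ in $K$.
Each element of $E$ is $h(x)$ for a function $h$ definable in $T$ without parameters.
Since $x>C$, this element lies in $\cO$ if and only if $h$ has a finite limit $c$ at $+\infty$, and in that case $h(x)-c\in\oo$.
Also $\sigma h(x)=h(x+1)$.
So $E$ is a shift subfield of $K$ whose isomorphism type does not depend on $K$.

We may thus view $E$ as a common subfield of $K$ and $\T_\sigma$.
As $\dot E\subseteq\dot\T$ contains the residues of the $\ell_n$ for $n\geq1$, it is $\omega$-free by Fact~\ref{fact:ADH}\ref{adh2}.
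Theorem~\ref{thm:mc} now gives $K\equiv\T_\sigma$, as well as model completeness.

The complete theory $\Tsh$ is axiomatized by $T$ and a recursive set of sentences, so it is decidable relative to $T$.
Conversely, $T$ is the theory of a reduct of $\T_\sigma$.
\end{proof}

\subsection{Other automorphisms}\label{subsec:other}
Let $g,h>\R$ satisfy $h\circ g=h+1$.
Then $f\mapsto f\circ h$ is an isomorphism from $\T_\sigma$ onto the expansion of the ordered valued exponential field $\T$ by $f\mapsto f\circ g$, so all our results hold for that expansion.
For $g=qx$ and $g=x^q$ with real $q>1$, take $h=\ell_1/\log q$ and $h=\ell_2/\log q$.
More generally, such an $h$ exists for every $g>x$ of exponentiality zero~\cite{Edg13}.
The simplest $g$ of nonzero exponentiality behaves differently.

\begin{proposition}
The exponential field $\T$ expanded by $\tau\colon f\mapsto f\circ\exp x$ defines $\Z$.
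\end{proposition}
\begin{proof}
For $k\in\Z$, let $e_k$ be the $k$th iterate of $\exp$ at $x$.
We first show that the definable set $Z:=\{f>\R:\tau f=\exp f\}$ equals $\{e_k:k\in\Z\}$.
Let $f\in Z$.
The $n$th iterated logarithm of $f$ is $f\circ\ell_n$, so $f\sim e_k$ for some $k$.
Replacing $f$ by $f\circ e_{-k}$, we may assume $f=x+\epsilon$ with $\epsilon\prec x$.
Then $\exp\epsilon=1+\exp(-x)\tau\epsilon$, so $\epsilon\prec1$.
If $\epsilon\neq0$, then $\epsilon\sim\exp(-x)\tau\epsilon\prec\tau\epsilon$, whereas $|\tau\epsilon|<|\epsilon|$ by monotonicity.
So $f=x$.

Next, let $I$ be the image of the $\R$-linear map $2\tau-1$.
Suppose $2\tau y-y=c\ell_n$ with $c\in\R^\times$.
Then $y\succ1$, so $y\prec\tau y$ and $y\sim\frac c2\ell_{n+1}$.
The difference $y_1:=y-\frac c2\ell_{n+1}$ satisfies $2\tau y_1-y_1=\frac c2\ell_{n+1}$.
Continuing, we find all $\ell_i$ with $i>n$ in the support of $y$, which is impossible in $\T$.
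Thus $x\notin I$.

Telescoping gives $2^ke_k-x\in I$ for all $k\in\Z$.
So for $c\in\R$ we have $ce_k-x\in I$ if and only if $c=2^k$.
As $\R$ is the fixed field of $\tau$, the set $2^\Z$ is definable, and hence so is $\Z$.
\end{proof}

\section{Future directions}\label{sec:open}

\subsection*{Quantifier elimination}
Theorem~\ref{thm:AKE} suggests that types in a model of $\Tsh$ are controlled by its residue $H$-field.
Making this precise would require a quantifier elimination for the differential exponential field of transseries, which is left open in~\cite{Kap}.

\begin{question}
Does $\Tsh$ eliminate quantifiers in a natural expanded language? Does it have NIP?
\end{question}

\subsection*{Existential closedness}
Our embedding theorem assumes that the field being embedded is $\sigma$-henselian, and we have not constructed $\sigma$-henselian extensions of arbitrary shift fields.

\begin{question}
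Is $\Tsh$ the model companion of the theory of shift fields?
\end{question}

A positive answer would show that a system of exponential-algebraic difference equations over $\Q(x)$ that is solvable in a shift field of germs of real sequences is solvable in $\T$.

\subsection*{The shift together with the derivation}
With two commuting operators, the relations satisfied by a pseudolimit need not come from a single equation, so the proof of Proposition~\ref{prop:imm} does not carry over.

\begin{question}
Is the expansion of $\T_\sigma$ by the derivation model complete?
\end{question}

\end{document}
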